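\documentclass[10pt]{amsart}
\usepackage[paper=a4paper,text={135mm,216mm},centering]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\d{\partial}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lk}{lk}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{organization}{Organization of the paper}
\numberwithin{equation}{section}

\begin{document}

\title{Hyperbolic 3-manifolds with prescribed weight and surgery number}
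\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ we construct infinitely many closed hyperbolic 3-manifolds with first homology $\Z$ and weight one fundamental group that are surgery on an $n$-component link in $S^3$, but are not homology cobordant to surgery on a link with fewer components. This answers a question of Hedden, Kim, Mark and Park. More generally, we determine which pairs of integers occur as the weight and the surgery number of a hyperbolic 3-manifold with given first homology, linking form and cohomology ring: only the elementary inequalities constrain them. As part of the proof we construct finitely generated perfect groups of arbitrarily large weight.
\end{abstract}

\maketitle

\section{Introduction}

Every closed, oriented 3-manifold $M$ has a description as Dehn surgery on a link in $S^3$ \cite{Lickorish,Wallace}. The least number of components in such a description, with rational coefficients allowed, is the \emph{surgery number} $DS(M)$ \cite{Auckly}. The \emph{weight} $\wt(G)$ of a group $G$ is the least size of a set that normally generates it, and we write $\wt(M)$ for $\wt(\pi_1(M))$. A link group is normally generated by one meridian from each component, so
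\begin{equation}\label{eq:basic}
\rk H_1(M)\leq \wt(M)\leq DS(M),
\end{equation}
where $\rk$ denotes the least number of generators. This paper is about how far these inequalities can be from equalities.

Most work on the second inequality concerns manifolds of weight one that are not surgery on a knot. Irreducible examples were found among homology lens spaces by Boyer and Lines \cite{BL}, and among homology spheres by Hom, Karakurt and Lidman \cite{HKL}. Hoffman and Walsh \cite{HW} gave hyperbolic examples with finite, non-trivial first homology; see also \cite{LP}. The first irreducible examples with $b_1=1$ are due to Hedden, Kim, Mark and Park \cite{HKMP}, who thereby answered a question from \cite{AFW}. Their main theorem gives infinitely many toroidal manifolds of weight one and first homology $\Z$ that are homology cobordant neither to surgery on a knot, nor to a Seifert manifold, nor to one another. They also gave Seifert examples, which Johnson \cite{Johnson} extended. They asked the following, and noted that it was open for homology spheres as well.

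\begin{question}[{\cite[Question 2]{HKMP}}]\label{question:HKMP}
Must a closed, orientable, hyperbolic 3-manifold with $b_1=1$ and weight one be surgery on a knot in $S^3$?
\end{question}

All of these results give the bound $DS\geq 2$. Larger bounds for manifolds with cyclic first homology were obtained only recently, by Daemi, Liu and Miller Eismeier \cite{DLM}. Using Fr{\o}yshov's instanton invariant $q_3$ \cite{Froyshov}, they showed that every positive integer is the surgery number of a hyperbolic homology sphere. Their theorem makes no assertion about the weight, so it does not decide whether $DS$ is bounded on manifolds of weight one.

Our first theorem answers Question~\ref{question:HKMP} negatively and shows that there is no such bound. Here a \emph{homology cobordism} is a smooth oriented cobordism into which both ends include by isomorphisms on integral homology.

\begin{theoremalpha}\label{theorem:A}
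For every $n\geq 2$ there is a family $\{M_k\}_{k\geq 1}$ of closed, oriented $3$-manifolds with the following properties.
\begin{enumerate}
\item $M_k$ is hyperbolic, $H_1(M_k)\cong\Z$, and $\pi_1(M_k)$ has weight $1$.
\item $DS(M_k)=n$.
\item Every manifold homology cobordant to $M_k$ has surgery number at least $n$.
\item No Seifert fibered manifold is homology cobordant to $M_k$.
\item The $M_k$ lie in distinct homology cobordism classes.
\end{enumerate}
\end{theoremalpha}

The examples of \cite{HKMP} are surgeries on a Hopf link with a knot tied into each component. We begin instead with a chain of $n$ knotted components. Killing the meridian at one end of the chain kills the remaining meridians in turn, so the weight is one. For suitable knots the resulting manifold receives a negative semi-definite cobordism from the sum of $n$ Poincar\'e spheres, and the inequality for $q_3$ proved in \cite{DLM} then determines its surgery number. Finally, we make the manifold hyperbolic by twisting one component along an unknot, which changes neither the weight nor the number of components.

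\subsubsection*{Other weights and other homology groups}
Following Cochran, Gerges and Orr \cite{CGO}, two closed, oriented 3-manifolds are \emph{$H_1$-bordant} if they are the ends of an oriented cobordism and both inclusions induce isomorphisms on $H_1$. By \cite{CGO}, this happens exactly when some isomorphism of first homology groups preserves the linking forms and the triple cup products with all cyclic coefficients. Our main result says that for hyperbolic manifolds in any $H_1$-bordism class, \eqref{eq:basic} and the non-triviality of $\pi_1$ are the only restrictions on the weight and the surgery number.

\begin{theoremalpha}\label{theorem:B}
Let $N$ be a closed, oriented $3$-manifold, and let $w$ and $n$ be integers with
\[\max\{1,\rk H_1(N)\}\leq w\leq n.\]
There is a family $\{M_k\}_{k\geq 1}$ of closed, oriented $3$-manifolds with the following properties.
\begin{enumerate}
\item $M_k$ is hyperbolic and $H_1$-bordant to $N$.
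\item $\wt(M_k)=w$ and $DS(M_k)=n$.
\item Every manifold homology cobordant to $M_k$ has surgery number at least $n$.
\item The $M_k$ lie in distinct homology cobordism classes.
\end{enumerate}
\end{theoremalpha}

The case $N=S^3$, $w=1$ settles the homology sphere version of Question~\ref{question:HKMP}.

\subsubsection*{Perfect groups}
Theorem~\ref{theorem:B} also makes the first inequality in \eqref{eq:basic} arbitrarily far from an equality, and this requires new groups. Wiegold asked whether finitely generated perfect groups always have weight at most one \cite[Problem 5.52]{Kourovka}. Chen and Lodha \cite{CL} showed that they do not, and constructed hyperbolic homology spheres of weight at least two. To our knowledge, no finitely generated perfect group was known to have weight greater than two.

\begin{theoremalpha}\label{theorem:C}
Every positive integer is the weight of a finitely generated perfect group.
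\end{theoremalpha}

The proof is short and independent of \cite{CL}. The groups are built from matrix-valued functions on a product of spheres, and a Borsuk--Ulam argument bounds their weight from below. By Theorem~\ref{theorem:B}, every positive integer is then the weight of a hyperbolic homology sphere, hence of a finitely presented perfect group. This also gives a proof without gauge theory that $DS$ is unbounded on hyperbolic homology spheres (Remark~\ref{remark:nogauge}).

\begin{organization}
Section~\ref{section:prelim} collects elementary facts about surgery, and Section~\ref{section:floer} derives the obstructions that we need from Floer theory. In Section~\ref{section:knots} we construct the cobordisms to which they apply. Section~\ref{section:hyperbolic} produces hyperbolic examples and proves Theorem~\ref{theorem:A}. Theorem~\ref{theorem:C} is proved in Section~\ref{section:groups}, which can be read on its own, and Theorem~\ref{theorem:B} in Section~\ref{section:links}. Section~\ref{section:last} discusses the weight up to homology cobordism.
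\end{organization}

\section{Topological preliminaries}\label{section:prelim}

Manifolds are smooth, compact and oriented, and 3-manifolds are closed and connected unless we say otherwise. Homology has integer coefficients by default. A cobordism $W$ from $Y$ to $Y'$ is connected and has $\d W=-Y\sqcup Y'$. For a link $C\subset M$, we write $\ncl{C}$ for the normal subgroup of $\pi_1(M)$ generated by its components. We use standard Kirby calculus \cite{GS}.

A \emph{framed link} in a homology sphere has a finite rational coefficient on each component. Its linking matrix $\Lambda$ has these coefficients on the diagonal, and the nullity of $\Lambda$ is the first Betti number of the surgered manifold.

Suppose that $L\subset S^3$ is a framed link. By reverse slam-dunks, each coefficient can be made integral at the cost of attaching a chain of unknots with framings at least $2$. Let $X^+(L)$ be the trace of the resulting link, and define $X^-(L)$ in the same way using framings at most $-2$. Both are simply connected and are bounded by the surgery on $L$. Over $\Q$, the intersection form of $X^+(L)$ is the sum of $\Lambda$ and a positive definite form, and that of $X^-(L)$ is the sum of $\Lambda$ and a negative definite form.

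For a homology sphere $\Sigma$ and a 3-manifold $M$, write
\[\Sigma\preceq M\]
if there is a negative semi-definite cobordism $W$ from $\Sigma$ to $M$ with $H_1(W)=0$. This condition depends only on the homology cobordism class of $M$. If $\Sigma'\preceq\Sigma\preceq M$, then $\Sigma'\preceq M$.

Call a link in $M$ \emph{admissible} if its components are null-homologous, have pairwise linking numbers zero, and are framed $\pm1$ relative to their Seifert framings.

\begin{lemma}\label{lemma:admissible}
Let $M'$ be the result of surgery on an admissible link $C\subset M$.
\begin{enumerate}
\item $M'$ is $H_1$-bordant to $M$.
\item $\pi_1(M')$ surjects onto $\pi_1(M)/\ncl{C}$.
\item If every framing is $-1$ and $\Sigma\preceq M$, then $\Sigma\preceq M'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Seifert longitudes of $C$ are null-homologous in the exterior of $C$. The fillings $M$ and $M'$ therefore kill the same subgroup of its first homology, and the trace of the surgery is an $H_1$-bordism. The trace has fundamental group $\pi_1(M)/\ncl{C}$ and is built from $M'$ with 2-handles, which gives (2). For (3), attach the trace to a cobordism ending at $M$. The cores of the handles, capped off by Seifert surfaces, add an orthogonal summand $\bigoplus(-1)$ to the intersection form.
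\end{proof}

\begin{lemma}\label{lemma:onesurgery}
If $M$ is obtained by Dehn surgery on a knot $K\subset Y$, then
\[DS(M)\leq DS(Y)+1\quad\text{and}\quad \wt(M)\leq \wt\bigl(\pi_1(Y)/\ncl{K}\bigr)+1.\]
\end{lemma}

\begin{proof}
For the first inequality, isotope $K$ into the link exterior of a surgery description of $Y$. For the second, let $K^*\subset M$ be the core of the surgery torus. Both $\pi_1(M)/\ncl{K^*}$ and $\pi_1(Y)/\ncl{K}$ are obtained from the group of $K$ by killing its peripheral subgroup.
\end{proof}

\section{Floer theory and an obstruction to small surgery number}\label{section:floer}

Let $P$ be the Poincar\'e sphere, oriented as $-1$-surgery on the left-handed trefoil. We need the following properties of Fr{\o}yshov's integer-valued invariant $q_3$.

\begin{theorem}[{\cite[Theorem 2]{DLM}}]\label{theorem:DLM}
We have $q_3(S^3)=0$, and $q_3(Y\#P)=q_3(Y)+1$ for every homology sphere $Y$. If $W$ is a cobordism from $Y$ to $Y'$ between homology spheres and $H_1(W)$ has no $2$-torsion, then $q_3(Y')-q_3(Y)\leq b^-(W)$.
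\end{theorem}

The next proposition extends the argument of \cite[Corollaries 1 and 3]{DLM} to manifolds with arbitrary first homology.

\begin{proposition}\label{prop:obstruction}
Suppose that $\#^nP\preceq M$. If $M=\d X$ and $H_1(X)=0$, then $b^-(X)+b_1(M)\geq n$. In particular, $DS(M)\geq n$.
\end{proposition}

\begin{proof}
Let $W$ be a cobordism as in the definition of $\preceq$, and put $Z=X\cup_M(-W)$. Then $\d Z=\#^nP$ and $H_1(Z)=0$. Theorem~\ref{theorem:DLM}, applied to $Z$ with a ball removed, gives $b^-(Z)\geq n$. By the Mayer--Vietoris sequence, the image of $H_2(X;\Q)\oplus H_2(-W;\Q)$ in $H_2(Z;\Q)$ has codimension at most $b_1(M)$. The two summands are orthogonal, and the second is positive semi-definite. Hence $b^-(Z)\leq b^-(X)+b_1(M)$.

If $M$ is surgery on $L\subset S^3$, take $X=X^+(L)$. Then $b^-(X)+b_1(M)$ is the number of non-positive eigenvalues of the linking matrix, which is at most the number of components of $L$.
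\end{proof}

To distinguish homology cobordism classes we use the correction term $d$ of Ozsv\'ath and Szab\'o \cite{OSz}, which is additive under connected sum.

\begin{lemma}\label{lemma:dbounded}
For a fixed $3$-manifold $M$, the set $\{d(\Sigma):\Sigma\preceq M\}$ is bounded above.
\end{lemma}

\begin{proof}
Let $W$ be a negative semi-definite cobordism from $\Sigma$ to $M$ with $H_1(W)=0$. Suppose that $\mathfrak s$ is a spin$^c$ structure on $W$ whose restriction $\mathfrak t$ to $M$ is torsion. Behrens and Golla \cite[Theorem 4.1]{BG} prove that
\[c_1(\mathfrak s)^2+b^-(W)\leq 4\underline d(M,\mathfrak t)-4d(\Sigma)+2b_1(M),\]
where $\underline d(M,\mathfrak t)\in\Q$ is their twisted correction term. Since $M$ has finitely many torsion spin$^c$ structures, it suffices to find $\mathfrak s$ for which the left side is non-negative.

A positive definite integral lattice of rank $b$ has a characteristic covector of square at most $b$ \cite[Theorem 1]{OS-lattice}. Apply this, with signs reversed, to $H_2(W)$ modulo the radical of its form, and pull the covector back to $H^2(W)=\operatorname{Hom}(H_2(W),\Z)$. The result is characteristic, so it equals $c_1(\mathfrak s)$ for some $\mathfrak s$, and $c_1(\mathfrak s)^2\geq -b^-(W)$. It vanishes on the image of $H_2(M)$, so its restriction to $M$ is torsion.
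\end{proof}

\section{Construction of semi-definite cobordisms}\label{section:knots}

For $m\geq1$, let $T_m$ be the left-handed $(2,2m+1)$ torus knot and let $\Sigma_m=S^3_{-1}(T_m)$, so that $\Sigma_1=P$. The surgery formula of \cite{NW} gives $d(\Sigma_m)=2\lceil m/2\rceil$. The knot $T_m$ is obtained from a diagram of $T_1$ by changing positive crossings to negative ones. Each such change is effected by $-1$-surgery on an unknot that has linking number zero with the knot. Lemma~\ref{lemma:admissible}(3) therefore gives
\begin{equation}\label{eq:sigma}
\#^nP\preceq\#^n\Sigma_m .
\end{equation}
For $p\geq2$, let $J_{p,m}$ be the $(p,-1)$-cable of $T_m$, where $p$ is the winding number.

\begin{lemma}\label{lemma:cable}
For every rational number $s$ with $-p-1\leq s<0$, there is a negative definite $2$-handle cobordism from $\Sigma_m$ to $S^3_s(J_{p,m})$.
\end{lemma}

\begin{proof}
For any knot $K$ and rational numbers $u<v<0$, there is a negative definite 2-handle cobordism from $S^3_u(K)$ to $S^3_v(K)$. This is \cite[Lemma 2.6]{OS-surgery}, applied to the mirror of $K$ and turned upside down. By \cite[Corollary 7.3]{Gordon},
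\[S^3_{-p-1}(J_{p,m})\cong S^3_{-(p+1)/p^2}(T_m).\]
Since $-1<-(p+1)/p^2$, we can pass from $\Sigma_m$ to this manifold by such a cobordism, and from there to $S^3_s(J_{p,m})$ by another.
\end{proof}

Given a framed link $L\subset S^3$ and a knot $J$, let $L^J$ be the result of tying a local copy of $J$ into each component, keeping the coefficients.

\begin{proposition}\label{prop:tying}
Let $L\subset S^3$ be an $n$-component framed link with negative semi-definite linking matrix. There is $p\geq 2$ such that for every $m\geq1$, the surgery $M$ on $L^{J_{p,m}}$ satisfies $\#^n\Sigma_m\preceq M$.
\end{proposition}

\begin{proof}
At any crossing of a diagram there are two ways to encircle the two strands by a small unknot. For one of them, a right-handed full twist changes the crossing. Thus $L$ is obtained from an unlink $U=U_1\cup\dots\cup U_n$ by blowing down $-1$-framed unknots $c_1,\dots,c_h$ that bound disjoint disks. After including meridians of $U$ among the $c_j$ if necessary, we may assume that $t_i=\sum_j\lk(c_j,U_i)^2$ is positive for each $i$. If $r_i$ is the coefficient of the $i$th component of $L$, then $U_i$ has coefficient $s_i=r_i-t_i$. This is negative, because $r_i\leq0$. Choose $p\geq 2$ with $s_i\geq-p-1$ for all $i$, and tie $J=J_{p,m}$ into each $U_i$, away from the disks.

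The manifold $X^-(L^J)\#h\overline{\mathbb{CP}}{}^2$ is negative semi-definite. It is obtained from $X^-(U^J)$ by attaching 2-handles along the $c_j$. These handles therefore form a negative semi-definite cobordism from $\#_iS^3_{s_i}(J)$ to $M$. Lemma~\ref{lemma:cable}, applied in each summand, gives a negative definite 2-handle cobordism from $\#^n\Sigma_m$ to $\#_iS^3_{s_i}(J)$. The two cobordisms meet along a rational homology sphere, so their union is negative semi-definite. Its first homology vanishes, since it is built from a homology sphere with 2-handles.
\end{proof}

\section{Hyperbolic examples}\label{section:hyperbolic}

Surgery on a null-homotopic hyperbolic knot is a known way to produce hyperbolic manifolds whose groups surject onto a given 3-manifold group; see Boileau and Wang \cite{BW}. In general it could raise both the weight and the surgery number. We avoid this by choosing the knot to be a crossing circle.

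We use a theorem of Myers \cite[Theorem 1.1]{Myers}: in a compact, connected, orientable 3-manifold with no spheres in its boundary, every properly embedded arc is homotopic rel endpoints to one with \emph{excellent} exterior. An excellent manifold is irreducible and boundary-irreducible, and all of its properly embedded incompressible annuli and tori are boundary-parallel.

\begin{proposition}\label{prop:hyperbolic}
Let $M$ be obtained by Dehn surgery on a knot $K\subset Y$, along a slope other than the meridian. There is a hyperbolic manifold $M'$ with the following properties.
\begin{enumerate}
\item $M'$ is obtained from $M$ by surgery on an admissible link whose components are null-homotopic and framed $-1$.
\item $M'$ is obtained by Dehn surgery on a knot $K'\subset Y$ such that $\pi_1(Y)/\ncl{K'}\cong\pi_1(Y)/\ncl{K}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be the exterior of $K$, and write $M=E\cup V$ with $V$ a solid torus. Two disjoint meridians $m_1,m_2$ divide $\d E$ into annuli $A$ and $A'$. Push an arc in the interior of $A$ into $E$, keeping its endpoints fixed, and homotope it rel endpoints to an arc $\alpha$ with excellent exterior $Q\subset E$. Then $M=Q\cup_S H$, where $S=\d Q$ has genus two and $H=V\cup\nu(\alpha)$ is a handlebody.

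Choose an arc $\beta\subset S$ from $m_1$ to $m_2$ that runs once over the tube around $\alpha$ and otherwise lies in $A$. A regular neighborhood of $A'\cup\beta$ in $S$ is a once-punctured torus $F_1$. Let $c=\d F_1$, and let $F_2$ be the once-punctured torus on the other side of $c$. In $\pi_1(F_1)$ we have $c=[\mu,\tau]$, where $\mu$ is a meridian of $K$ and $\tau$ runs along $\beta$ and returns across $A'$. We record three facts.
\begin{enumerate}
\item[(a)] $c$ is null-homotopic in $E$. Indeed, $\tau$ is homotopic into $\d E$ by the choice of $\alpha$, so it commutes with $\mu$.
\item[(b)] $c$ is unknotted in $Y$, since it bounds a band sum of two meridian disks of $K$ in $\nu(K)\cup\nu(\alpha)$.
\item[(c)] $c$ is non-trivial in $\pi_1(H)$. This group is free on $\tau$ and the core $x$ of $V$, and $\mu=x^q$ with $q\neq0$.
\end{enumerate}

We claim that the exterior $M_c$ of $c$ in $M$ is hyperbolic. It is the union of copies of $Q$ and $H$ along $F=F_1\sqcup F_2$. Its boundary is the union of annuli $A_Q\subset\d Q$ and $A_H\subset\d H$, each corresponding to a neighborhood of $c$ in $S$. A compressible once-punctured torus has null-homotopic boundary. By (c) and the boundary-irreducibility of $Q$, the surface $F$ is therefore incompressible in both $H$ and $Q$. It follows that $M_c$ is irreducible and that $\pi_1(Q)$ injects into $\pi_1(M_c)$. In particular, $\pi_1(M_c)$ contains the closed surface group $\pi_1(S)$. So $M_c$ is not Seifert fibered, because the group of a Seifert manifold with boundary is virtually the product of a free group and $\Z$.

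Let $\mathcal T\subset M_c$ be an incompressible torus, isotoped to meet $F$ in as few circles as possible. Neither $Q$ nor $H$ contains an incompressible torus, so $F$ cuts $\mathcal T$ into incompressible annuli, which lie alternately in $Q$ and in $H$.

Each such annulus in $Q$ is parallel to an annulus in $\d Q$. By minimality the latter is not contained in $F$, so it contains $A_Q$. Hence every circle of $\mathcal T\cap F$ is parallel to $c$ in $S$.

Now let $B$ be one of the annuli in $H$. Its boundary circles cobound an annulus $B'\subset \d H$. Since $H$ is a handlebody, $B$ is boundary-compressible. A boundary-compressing disk meets $\d H$ in an arc joining the two components of $\d B$, and this arc lies in $B'$ because $c$ is separating. The boundary compression thus turns $B$ into a disk whose boundary bounds a disk in $B'$. As $H$ is irreducible, $B$ is parallel to $B'$. By minimality, $B'$ contains $A_H$.

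The annuli in $Q$ are therefore nested around $A_Q$, and those in $H$ are nested around $A_H$. The innermost annulus on each side is bounded by the two circles of $\mathcal T\cap F$ nearest to $\d F$. These two annuli together make up $\mathcal T$, which is consequently boundary-parallel. Thurston's hyperbolization theorem \cite{Thurston} now proves the claim.

By the hyperbolic Dehn filling theorem \cite{Thurston}, $M'=M_{-1/\ell}(c)$ is hyperbolic for large $\ell$. The coefficient refers to the framing given by $F_1$, which is the Seifert framing in both $M$ and $Y$. This surgery is equivalent to $-1$-surgery on $\ell$ parallel copies of $c$, so (1) follows from (a).

The manifold $M'$ is also a surgery on $K\subset Y_{-1/\ell}(c)$. By (b), $Y_{-1/\ell}(c)\cong Y$; let $K'$ be the image of $K$. The longitude of $c$ is null-homotopic in $Y\setminus c$, so the slopes $-1/\ell$ and $\infty$ kill the same normal subgroup of $\pi_1(Y\setminus c)$. This gives (2).
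\end{proof}

Theorems~\ref{theorem:A} and~\ref{theorem:B} both follow from the next proposition.

\begin{proposition}\label{prop:main}
Let $N_0$ be surgery on a $w$-component framed link $L\subset S^3$ with negative semi-definite linking matrix, and let $n\geq w\geq1$. There are infinitely many hyperbolic manifolds $M$, in distinct homology cobordism classes, such that
\begin{enumerate}
\item $M$ is $H_1$-bordant to $N_0$, and $\pi_1(M)$ surjects onto $\pi_1(N_0)$;
\item $\wt(M)\leq w$ and $DS(M)\leq n$;
\item $\#^nP\preceq M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $L=L_1\cup\dots\cup L_w$. If $n=w$, put $L'=L$. Otherwise, form $L'$ by adding components $L_{w+1},\dots,L_n$, each a small meridian of the one before. Give $L_n$ the framing $-1$, give $L_i$ the framing $-2$ for $w<i<n$, and lower the coefficient of $L_w$ by one. Blowing down $L_n,\dots,L_{w+1}$ in turn recovers $L$. So surgery on $L'$ gives $N_0$, and the linking matrix of $L'$ is negative semi-definite.

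Take $p$ from Proposition~\ref{prop:tying} for $L'$. Fix $m\geq1$, let $J=J_{p,m}$, and let $M^0$ be surgery on $(L')^J$. Then $\#^n\Sigma_m\preceq M^0$. The copies of $J$ can be untied by crossing changes, that is, by surgery on an admissible link, so $M^0$ is $H_1$-bordant to $N_0$. Abelianizing the group of each copy of $J$ maps the group of $(L')^J$ onto that of $L'$, preserving meridians and longitudes. Hence $\pi_1(M^0)$ surjects onto $\pi_1(N_0)$.

Let $Y$ be surgery on the first $n-1$ components of $(L')^J$, and let $K\subset Y$ be the last component. Write $\mu_i$ and $\lambda_i$ for the meridians and longitudes. We claim that $G=\pi_1(Y)/\ncl{K}$ is normally generated by $\mu_1,\dots,\mu_{w-1}$. This is clear if $n=w$. If $n>w$, then $K$ is homotopic to $\mu_{n-1}^{\pm1}$, so $\mu_{n-1}=1$ in $G$. Suppose that $\mu_{n-1},\dots,\mu_i$ are trivial in $G$ for some $i>w$. Then $G$ is a quotient of the group of the first $i-1$ components, in which $\lambda_i$ is conjugate to $\mu_{i-1}^{\pm1}$. The framing of the $i$th component is integral, so its surgery relation gives $\lambda_i=1$ in $G$. Thus $\mu_{i-1}=1$. By induction $\mu_{n-1},\dots,\mu_w$ are all trivial in $G$, which proves the claim.

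Apply Proposition~\ref{prop:hyperbolic} to $M^0$, viewed as a surgery on $K\subset Y$, and call the resulting hyperbolic manifold $M(m)$. Lemma~\ref{lemma:admissible} gives (1) and shows that $\#^n\Sigma_m\preceq M(m)$. Together with \eqref{eq:sigma}, this gives (3). Lemma~\ref{lemma:onesurgery} gives (2). Finally, $d(\#^n\Sigma_m)\to\infty$ as $m\to\infty$. By Lemma~\ref{lemma:dbounded}, each homology cobordism class contains $M(m)$ for only finitely many $m$, and we pass to a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:A}]
Apply Proposition~\ref{prop:main} to the $0$-framed unknot. This gives (1), (5) and $DS(M_k)\leq n$. Any manifold $M'$ homology cobordant to $M_k$ satisfies $\#^nP\preceq M'$, so Proposition~\ref{prop:obstruction} gives (2) and (3). If $M'$ were Seifert fibered, then $-M'$ would bound a simply connected, negative semi-definite plumbing \cite[Proposition 5.1]{HKMP}. Reversing its orientation and applying Proposition~\ref{prop:obstruction}, we would get $n\leq b_1(M')=1$. This proves (4).
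\end{proof}

\begin{remark}
Before the last twisting, the examples are explicit. For the $0$-framed unknot, $L'$ is a chain of $n$ unknots framed $-1,-2,\dots,-2,-1$. Undoing each clasp with one blow-up gives $s_i\in\{-2,-4\}$ in the proof of Proposition~\ref{prop:tying}, so $p=3$ suffices. Thus tying the $(3,-1)$-cable of the left-handed trefoil into each component of this chain gives a homology $S^1\times S^2$ of weight one and surgery number $n$.
\end{remark}

\section{Perfect groups of large weight}\label{section:groups}

The construction combines two older ideas. Topological arguments on spaces of representations were used to find non-trivial quotients by Gerstenhaber and Rothaus \cite{GR} and by Howie \cite{Howie}. Groups generated by elementary matrices were proposed as a source of examples for Wiegold's problem by Monod, Ozawa and Thom \cite{MOT}. Our elementary matrices are defined only locally, in the charts of a non-trivial bundle of matrix algebras; compare \cite{Voronetsky}.

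Put
\[s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad t=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.\]
The signed permutation matrices $s\otimes 1$, $t\otimes1$, $1\otimes s$ and $1\otimes t$ are involutions that commute up to sign. Conjugation by them defines an action of $V=(\Z/2)^4$ on $M_4(\R)$. The sixteen matrices $a\otimes b$, with $a,b\in\{1,s,t,st\}$, form a basis of eigenvectors with distinct characters. Hence the quotient $\mathfrak m=M_4(\R)/\R I$ is the sum of the fifteen non-trivial characters of $V$.

Fix $k\geq1$. Let $V$ act freely on $\widetilde B=(S^{15k})^4$ by the antipodal maps of the factors, with quotient $B=(\R\mathbb P^{15k})^4$. Let $\mathcal G$ be the group of continuous $V$-equivariant maps $\widetilde B\to SL_4(\R)$, under pointwise multiplication.

\begin{lemma}\label{lemma:BU}
For any $g_1,\dots,g_k\in\mathcal G$ there is a point $b\in\widetilde B$ at which every $g_i(b)$ is a scalar matrix.
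\end{lemma}

\begin{proof}
The $g_i$ define an equivariant map $\widetilde B\to\mathfrak m^k$, that is, a section of the rank $15k$ vector bundle $\widetilde B\times_V\mathfrak m^k$ over $B$. The top Stiefel--Whitney class of this bundle is $\prod_\chi\chi^k$, where $\chi$ runs over the fifteen non-zero linear forms in
\[H^*(B;\F_2)=\F_2[x_1,\dots,x_4]/(x_1^{15k+1},\dots,x_4^{15k+1}).\]
This is a non-zero polynomial of degree $15k$, and there are no relations in that degree. So the section has a zero.
\end{proof}

\begin{proposition}\label{prop:perfect}
The group $\mathcal G$ has a finitely generated perfect subgroup of weight greater than $k$.
\end{proposition}

\begin{proof}
Cover $B$ by finitely many small, geodesically convex open balls $U_\alpha$, so that each $U_\alpha\cap U_\beta$ is connected or empty. Choose a sheet $\widetilde U_\alpha\subset\widetilde B$ over each $U_\alpha$. Suppose that $1\leq i,j\leq 4$ are distinct and that $a\colon B\to\R$ is continuous with support in $U_\alpha$. Let $e^\alpha_{ij}(a)\in\mathcal G$ be the equivariant map that equals the elementary matrix $I+aE_{ij}$ on $\widetilde U_\alpha$ and equals $I$ off the preimage of $U_\alpha$. For distinct $i,j,l$ we have the usual relations
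\begin{equation}\label{eq:steinberg}
e^\alpha_{ij}(a)\,e^\alpha_{ij}(a')=e^\alpha_{ij}(a+a'),\qquad [e^\alpha_{il}(a),e^\alpha_{lj}(a')]=e^\alpha_{ij}(aa').
\end{equation}
Over $U_\alpha\cap U_\beta$ the two chosen sheets differ by a single element of $V$, which acts through conjugation by a signed permutation matrix. So if $a$ is supported in $U_\alpha\cap U_\beta$, then
\begin{equation}\label{eq:transition}
e^\alpha_{ij}(a)=e^\beta_{i'j'}(a)^{\pm1}\quad\text{for some }i'\neq j'.
\end{equation}

Choose a partition of unity $\{f_\alpha\}$ with $\operatorname{supp}f_\alpha\subset U_\alpha$. Choose also continuous functions $\varphi_\alpha$, supported in $U_\alpha$, with $\varphi_\alpha=1$ on $\operatorname{supp}f_\alpha$. Let $\Phi$ be the finite set consisting of the constant function $1$ and all the $f_\alpha$ and $\varphi_\alpha$. Define
\[\Gamma=\bigl\langle\, e^\alpha_{ij}(\varphi_\alpha x)\ :\ \text{all }\alpha,\ i\neq j,\ x\in\Phi\,\bigr\rangle\subset\mathcal G .\]

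We first show that $e^\alpha_{ij}(f_\alpha y)\in[\Gamma,\Gamma]$ whenever $y$ is a product of one or more elements of $\Phi$. Since $f_\alpha=\varphi_\alpha f_\alpha$, the elements $e^\alpha_{ij}(f_\alpha)$ are among the generators of $\Gamma$. If $e^\alpha_{il}(f_\alpha y)\in\Gamma$ for all $i\neq l$ and $x\in\Phi$, then \eqref{eq:steinberg} gives
\[e^\alpha_{ij}(f_\alpha yx)=[e^\alpha_{il}(f_\alpha y),\,e^\alpha_{lj}(\varphi_\alpha x)]\in[\Gamma,\Gamma].\]
The assertion follows by induction on the number of factors.

Now take a generator of $\Gamma$ and use the partition of unity to write
\[e^\alpha_{ij}(\varphi_\alpha x)=\prod_\beta e^\alpha_{ij}(f_\beta\varphi_\alpha x).\]
By \eqref{eq:transition}, each non-trivial factor has the form $e^\beta_{i'j'}(f_\beta\varphi_\alpha x)^{\pm1}$, and so lies in $[\Gamma,\Gamma]$. Thus $\Gamma$ is perfect.

Finally, let $g_1,\dots,g_k\in\Gamma$, and take $b$ as in Lemma~\ref{lemma:BU}. Evaluation at $b$ is a homomorphism $\Gamma\to PSL_4(\R)$ that kills every $g_i$. It is non-trivial: some $f_\alpha$ is non-zero at the image of $b$ in $B$, and then $e^\alpha_{12}(f_\alpha)$ is not scalar at $b$. Hence $g_1,\dots,g_k$ do not normally generate $\Gamma$.
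\end{proof}

Theorem~\ref{theorem:C} is contained in the following statement, whose extra strength we will use to handle non-integral surgery coefficients.

\begin{corollary}\label{corollary:minimal}
For every $w\geq1$ there is a finitely generated perfect group $\Gamma$ of weight $w$ in which every non-trivial element belongs to a normally generating set of size $w$.
\end{corollary}

\begin{proof}
Let $\Gamma_0$ be a finitely generated perfect group of weight at least $w$, and consider the normal subgroups $R$ with $\wt(\Gamma_0/R)\geq w$. The union of a chain of such subgroups is again one. Indeed, if the union and $w-1$ further elements normally generated $\Gamma_0$, then the same would hold for some member of the chain, because $\Gamma_0$ is finitely generated. By Zorn's lemma there is a maximal such $R$. The group $\Gamma=\Gamma_0/R$ has weight at least $w$, and its quotient by the normal closure of any non-trivial element has weight at most $w-1$.
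\end{proof}

\section{Surgeries with prescribed weight}\label{section:links}

To prove Theorem~\ref{theorem:B} we need a $w$-component link, with negative semi-definite linking matrix, whose surgery lies in a given $H_1$-bordism class and has weight $w$. We arrange the linking matrix first.

\begin{lemma}\label{lemma:presentation}
Suppose that $H_1(N)$ is generated by $w\geq1$ elements, and let $\nu\geq2$ be an integer. Then $N$ is surgery on a $w$-component framed link in a homology sphere, such that the linking matrix is negative semi-definite, the denominator of the first coefficient is not divisible by $\nu$, and the other coefficients are integers.
\end{lemma}

\begin{proof}
We induct on $w$. If $w=1$, let $E$ be the exterior of a knot generating $H_1(N)$. Then $H_1(E,\d E)=0$. By duality and $\chi(E)=0$, we have $H_1(E)\cong\Z$, and $H_1(\d E)$ surjects onto this group. Choose an oriented basis $\mu,\lambda$ of $H_1(\d E)$ in which $\lambda$ generates the kernel. Let $N$ be the filling along $p\mu+q\lambda$, with $p\geq0$. For each $h\in\Z$, the filling along $\mu+h\lambda$ is a homology sphere, and $N$ is surgery on its core with coefficient $p/(q-hp)$. If $p=0$ we are done. Otherwise the coefficient is negative for large $h$. Consecutive values of $h$ give coprime denominators, and one of the two is not divisible by $\nu$.

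Let $w\geq2$, and write $H_1(N)=\bigoplus_{i=1}^w\Z/a_i$ with $a_i\geq0$ and $a_1\mid a_2\mid\dots\mid a_w$. Let $\gamma$ be a knot generating the last summand, and let $N'$ be an integral surgery on $\gamma$. If $b_1(N)=0$, choose the framing so that the trace is positive definite.

Let $\ell$ be a prime. If $\ell\nmid a_w$, then $H_1(N;\F_\ell)=0$, so $\dim H_1(N';\F_\ell)\leq1$. If $\ell\mid a_w$, then $\gamma$ is non-zero in $H_1(N;\F_\ell)$. By duality its meridian is then zero in $H_1(N\setminus\gamma;\F_\ell)$, and $H_1(N';\F_\ell)\cong H_1(N;\F_\ell)/\langle\gamma\rangle$. In both cases the dimension is at most $w-1$, so $H_1(N')$ is generated by $w-1$ elements.

By induction, $N'$ is surgery on a link of the required kind with $w-1$ components and linking matrix $\Lambda'$. Adding the knot dual to $\gamma$, with its integral framing, gives a description of $N$ whose linking matrix $\Lambda$ has $\Lambda'$ as a principal submatrix. If $b_1(N)>0$, then $a_w=0$, and the argument above with rational coefficients gives $b_1(N')=b_1(N)-1$. So $\Lambda$ and $\Lambda'$ have the same rank, and $\Lambda$ is negative semi-definite. If $b_1(N)=0$, then $b_1(N')=0$ and $\Lambda'$ is negative definite. Over $\Q$, the matrix $\Lambda$ is the sum of $\Lambda'$ and the form of the trace from $N'$ to $N$, which is negative definite by our choice of framing.
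\end{proof}

Next we map the link group onto a given perfect group, with control of the peripheral elements. For knots, results of this kind go back to Gonz\'alez-Acu\~na \cite{GA} and to Johnson and Livingston \cite{JL}.

\begin{lemma}\label{lemma:finger}
Let $A$ and $B$ be disjoint oriented links in a $3$-manifold $Z$. Let $\rho\colon\pi_1(Z\setminus A)\to\Gamma$ be a surjection onto a perfect group that is normally generated by the images of the meridians of $A$. Given elements $g_j\in\Gamma$ and integers $n_{ij}$, there is an isotopy of $B$ in $Z$ during which $B_j$ crosses $A_i$ algebraically $n_{ij}$ times, and after which $\rho(B_j)$ is conjugate to $g_j$.
\end{lemma}

\begin{proof}
Pushing a finger of $B_j$ along an arc and across $A_i$ multiplies its class by any desired conjugate of a meridian of $A_i$ or its inverse. First use such moves to achieve the numbers $n_{ij}$. Every element of $\Gamma$ is the image of a word in conjugates of meridians. Since $\Gamma$ is perfect, every element is also the image of a product of commutators of such words, in which each meridian has exponent sum zero. Further finger moves therefore give $\rho(B_j)$ any value without changing the algebraic counts.
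\end{proof}

\begin{proposition}\label{prop:weight}
If $w\geq\max\{1,\rk H_1(N)\}$, there is a $w$-component framed link in $S^3$, with negative semi-definite linking matrix, whose surgery $N_0$ is $H_1$-bordant to $N$ and has weight $w$.
\end{proposition}

\begin{proof}
Take $\Gamma$ from Corollary~\ref{corollary:minimal} and choose $g_1\neq1$ in $\Gamma$. Apply Lemma~\ref{lemma:presentation}, with $\nu$ the order of $g_1$ if this is finite and $\nu=2$ otherwise. We obtain a link $L$ in a homology sphere $\Sigma$ whose first coefficient has denominator $q$ with $g_1^q\neq1$. So there are $g_2,\dots,g_w$ such that $g_1^q,g_2,\dots,g_w$ normally generate $\Gamma$. Let $\gamma=\gamma_1\cup\dots\cup\gamma_w\subset N$ be the cores of the surgery tori, so that $N\setminus\gamma=\Sigma\setminus L$.

\emph{Step 1: a homology sphere whose group surjects onto $\Gamma$.} Choose a surjection from the free group $\pi_1(\#^hS^1\times S^2)$ onto $\Gamma$. Since $\Gamma$ is perfect, each free generator is homologous to a knot in the kernel. Integral surgery on these $h$ knots gives a homology sphere $\Sigma_\Gamma$ whose group surjects onto $\Gamma$. Like every homology sphere, $\Sigma_\Gamma$ is surgery on an admissible link $C\subset S^3$ \cite[Lemma 12.2]{Saveliev}.

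\emph{Step 2: prescribing the meridians.} Place $C$ in a ball in $N\setminus\gamma$. Surgery on $C$ gives $N_1=N\#\Sigma_\Gamma$, which is $H_1$-bordant to $N$. Let $\rho$ denote the surjection $\pi_1(N_1)\to\pi_1(\Sigma_\Gamma)\to\Gamma$, and also its composition with $\pi_1(N\setminus C)\to\pi_1(N_1)$. The images of the meridians of $C$ normally generate $\Gamma$. By Lemma~\ref{lemma:finger}, we can isotope $\gamma$ in $N$, crossing each component of $C$ algebraically zero times, until each $\rho(\gamma_j)$ is conjugate to $g_j$.

Equivalently, we can keep $\gamma$ fixed and isotope $C$. The components of $C$ remain null-homologous in $N\setminus\gamma=\Sigma\setminus L$. Their linking numbers and framings can be computed with Seifert surfaces there, so $C$ is admissible in $\Sigma$ as well as in $N$. Surgery on $C$ thus turns $\Sigma$ into a homology sphere $\Sigma'$, in which $L$ has the same linking matrix and has surgery $N_1$. In the surgery tori, the meridians of $L$ are homotopic to $\gamma_1^{\pm q},\gamma_2^{\pm1},\dots,\gamma_w^{\pm1}$. Their images therefore normally generate $\Gamma$.

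\emph{Step 3: passing to $S^3$.} Some admissible link $C'\subset\Sigma'\setminus L$ of $\Sigma'$ has surgery $S^3$, namely the dual of an admissible surgery description of $\Sigma'$. Apply Lemma~\ref{lemma:finger} with $A=L$, $B=C'$ and the surjection $\pi_1(\Sigma'\setminus L)\to\pi_1(N_1)\to\Gamma$. After an isotopy in $\Sigma'$, every component of $C'$ lies in the kernel and has linking number zero with every component of $L$. Surgery on $C'$ now turns $L$ into a link in $S^3$ with the same linking matrix. Its surgery $N_0$ is obtained from $N_1$ by surgery on $C'$, which is admissible in $N_1$. By Lemma~\ref{lemma:admissible}, $N_0$ is $H_1$-bordant to $N$ and $\pi_1(N_0)$ surjects onto $\Gamma$. Hence $w\leq\wt(N_0)\leq DS(N_0)\leq w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:B}]
Apply Proposition~\ref{prop:main} to the link given by Proposition~\ref{prop:weight}. This gives (1) and (4). Each $M_k$ has weight at most $w$, and its group surjects onto $\pi_1(N_0)$, so $\wt(M_k)=w$. We have $DS(M_k)\leq n$. Every $M'$ homology cobordant to $M_k$ satisfies $\#^nP\preceq M'$, and so has $DS(M')\geq n$ by Proposition~\ref{prop:obstruction}. This proves (2) and (3).
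\end{proof}

\begin{remark}\label{remark:nogauge}
Propositions~\ref{prop:hyperbolic} and~\ref{prop:weight} use no Floer theory. Taking $N=S^3$, and combining them by means of Lemmas~\ref{lemma:admissible} and~\ref{lemma:onesurgery}, we get a hyperbolic homology sphere with $\wt=DS=n$ for every $n\geq1$. This is a second proof of the unboundedness established in \cite{DLM}.
\end{remark}

\section{Weight and homology cobordism}\label{section:last}

One might try to deduce Theorem~\ref{theorem:A} from \cite{DLM} by starting with $(\#^{n-1}P)\#(S^1\times S^2)$ and lowering its weight through a homology cobordism. This cannot succeed. Let $h$ denote Fr{\o}yshov's instanton homomorphism on the homology cobordism group, which is non-zero on $P$. Daemi \cite[Theorem 4 and Corollary 1]{Daemi} proved that if $h(Y)\neq0$, then in any homology cobordism from $Y$ to $Y'$, both inclusions induce non-trivial maps on $\pi_1$.

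\begin{proposition}
If $Y$ is a homology sphere with $h(Y)\neq0$, then no manifold of weight one is homology cobordant to $Y\#(S^1\times S^2)$.
\end{proposition}

\begin{proof}
Suppose that $W$ is a homology cobordism from $Y\#(S^1\times S^2)$ to $M$, and that a knot $\gamma$ normally generates $\pi_1(M)$. The trace $W'$ of an integral surgery on $\gamma$ is a simply connected cobordism from $M$ to some $Y'$. Stack the 1-handle cobordism from $Y$ to $Y\#(S^1\times S^2)$, then $W$, then $W'$. Since $\gamma$ generates $H_1(M)$, the two handles cancel homologically, and the result is a homology cobordism from $Y$ to $Y'$. The inclusion of $Y'$ factors through $W'$, so it is trivial on $\pi_1$. This contradicts Daemi's theorem.
\end{proof}

Theorem~\ref{theorem:B} bounds the surgery number from below throughout a homology cobordism class. We have not proved the corresponding statement for the weight, and we end by asking for it.

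\begin{question}
Given $w\geq3$, is there a 3-manifold with first homology $\Z$ that is not homology cobordant to any manifold of weight less than $w$?
\end{question}

\end{document}
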